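# Odd Dimensional Modules for Finite 2-Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an indecomposable module of odd dimension for a finite $2$-group, over an algebraically closed field $k$ of characteristic two. Benson conjectured that $M\otimes M^*$ is the direct sum of $k$ and indecomposable modules whose dimensions are multiples of four. We prove this conjecture. In particular the odd dimensional indecomposable modules form an abelian group, and we show that this group has no odd torsion.

The method is to attach a tensor category to each indecomposable module, and to lift separable rings through these categories one at a time.

## Preface

In this paper we prove a conjecture of Benson on tensor products of modular representations. The cyclic group of order eight in characteristic two shows what is at issue. If $J_n$ is its indecomposable module of dimension $n$, then
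$$J_3\otimes J_5\cong J_7\oplus 2J_4,\qquad J_5\otimes J_5\cong J_1\oplus 2J_4\oplus 2J_8 .$$
Each product has one summand of odd dimension. Keeping only this summand turns $J_1,J_3,J_5,J_7$ into a Klein four group. Our main theorem says that every finite $2$-group gives a group in this way.

**Theorem.** *Let $G$ be a finite $2$-group, $k$ an algebraically closed field of characteristic two, and $M$ an indecomposable $kG$-module of odd dimension.*

1. *If $M'$ is another such module, then $M\otimes M'$ has exactly one indecomposable summand of odd dimension. Taking this summand makes the isomorphism classes of such modules into an abelian group $\mathbb T(G)$, in which $M^*$ is inverse to $M$.*
2. *The group $\mathbb T(G)$ has no non-trivial elements of odd order.*
3. *Every indecomposable summand of $M\otimes M^*$ other than $k$ has dimension divisible by four.*

Parts (1) and (2) are proved in Theorem 4.2.1, and part (3) in Theorem 4.3.3. This settles Conjecture 1.1 of [B1], which is repeated among the open problems in [B2]. In the notation of [B2], it follows that $a_{\max}(G)$ is the group ring of $\mathbb T(G)$. The Banach algebra $\hat a_{\max}(G)$ is therefore the $\ell^1$ algebra of this group, weighted by dimension.

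The conjecture was known for cyclic, dihedral and semidihedral groups, from the classification of their modules; see [A, B2]. Cao and Vashaw [CV] studied it for monomial modules. The closest general result is due to Coulembier, Etingof and Ostrik [CEO]. They showed that discarding the even dimensional indecomposables leaves the representations of a group scheme, whose identity component is diagonalisable and whose component group is profinite of odd order. Parts (1) and (2) say that this component group is trivial.

A non-trivial component group would give a separable commutative ring in a quotient of the module category. We show that such rings always come from $G$-sets. In Chapter 1 we attach a tensor category to each indecomposable module $W$. The obstruction to lifting a separable ring past $W$ lies in the stable category of this tensor category. Chapters 2 and 3 classify separable rings in these stable categories, as far as we need, and Chapter 4 deduces the theorem.

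Several ideas come from elsewhere.

- Theorem 1.2.2 builds on the splitting ideals of [BEO] and on Stroiński's treatment [St] of the case of finitely many indecomposables. Its third step adapts an argument of Etingof and Penneys [EP].
- The problem of classifying separable rings in stable module categories is due to Balmer [Ba2]. Cyclic groups were treated in [BaC], and groups of $p$-rank one in [NP].
- Section 2.3 is modelled on the triviality of stratified bundles on the projective line [Gi].
- Section 3.2 uses the Lie algebra analogue of the fact that two involutions generate a dihedral group.

**Notation.** Until Section 4.4 we take $k=\bar{\mathbb F}_2$. Monoidal categories are symmetric, $k$-linear and idempotent complete, and monoidal functors are symmetric. A *tensor category* is a rigid abelian monoidal category with objects of finite length and $\operatorname{End}(\mathbf 1)=k$. It has *moderate growth* if the length of $X^{\otimes n}$ is at most exponential in $n$ for every $X$. Tensor ideals are ideals of morphisms unless they are called thick. We write $k^\Sigma$ for the ring of functions on a finite set $\Sigma$.

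## Chapter 1. Cells

### 1.1. Separable rings

**Definition 1.1.1.** A *separable ring* in a monoidal category is a commutative algebra $(A,m,u)$ with a morphism $\varepsilon\colon\mathbf 1\to A\otimes A$ satisfying $m\varepsilon=u$ and $(a\otimes1)\varepsilon=(1\otimes a)\varepsilon$. A *point* of $A$ is a ring map $A\to\mathbf 1$. We say that $A$ is *split* if $A\cong\mathbf 1^d$.

The following facts are standard; compare [Ba1].

**Lemma 1.1.2.** *Let $A$ be a separable ring.*

1. *If $f,g\colon A\to R$ are maps of commutative rings, then $e(f,g)=m(f\otimes g)\varepsilon$ is the largest idempotent of $R$ on which they agree.*
2. *The Hochschild cohomology of $A$ vanishes in positive degrees. In particular, derivations into $A$-modules vanish.*
3. *If $A$ is dualisable then $A\cong A^*$.*
4. *In a tensor category of moderate growth, $A$ is a ring $k^\Sigma$ in a tensor subcategory $\operatorname{Rep}\Gamma$, with $\Gamma$ a finite group.*

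*Proof.* Parts (1) and (2) are proved as for ordinary rings.

For (3), multiplication by $\varepsilon$ projects the $A$-module $A\otimes A$ onto a summand $A$, and so has trace $1$. This says that $\varepsilon$ is a copairing for the trace form.

For (4), let $A^{[n]}$ be the factor of $A^{\otimes n}$ on which the $n$ maps from $A$ have $e(f,g)=0$ in pairs. If it is non-zero, then by (1) the $n!$ permutations of the factors are linearly independent on it. By moderate growth there is a largest $n$ with $A^{[n]}\ne0$. An indecomposable factor $R$ of this ring satisfies $R\otimes A\cong R^n$, and hence $R\otimes R\cong R^\Gamma$ with $\Gamma=\operatorname{Aut}R$. Now use Galois descent. ∎

For an automorphism $z$ of $A$, we write $A^z$ for the factor $e(1,z)A$.

**Theorem 1.1.3** (Ramzi [R]). *In an additively symmetric monoidal $\infty$-category, a separable ring $A$ in the homotopy category lifts essentially uniquely to a commutative algebra. For any commutative algebra $R$, the space of algebra maps $A\to R$ is discrete, and is the set of ring maps in the homotopy category.*

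In a rigid category, a tensor ideal is determined by its morphisms with target $\mathbf 1$. For the ideal generated by $\alpha\colon X\to\mathbf 1$, these are the morphisms factoring through $\alpha$.

**Lemma 1.1.4.** *Let $\mathcal B$ be a rigid monoidal category with finite dimensional Hom spaces. Let $\mathfrak r$ be a tensor ideal containing the identity of no non-zero object. Then a separable ring structure on $A$ in $\mathcal B/\mathfrak r$ lifts to $\mathcal B$.*

*Proof.* Lift $m,u,\varepsilon$, and let $\mathfrak d\subseteq\mathfrak r$ be the tensor ideal generated by the errors in the axioms. These errors lie in finitely many fixed Hom spaces, so we may choose the lifts to make $\mathfrak d$ minimal.

Work modulo $\mathfrak d^2$. For a bimodule $N$ in $\mathcal B/\mathfrak d$, the Hochschild complex $(\mathfrak d/\mathfrak d^2)(A^{\otimes *},N)$ is exact in positive degrees. The associator is a $3$-cocycle, so we may correct $m$ to be associative. Then $u^2$ is an idempotent lifting the unit, and so is a unit. The commutator is a derivation into the module $A^*\otimes A$, and so vanishes. The failure of $\varepsilon$ to be central is a $1$-cocycle, so we may correct $\varepsilon$, and then divide it by $m\varepsilon$.

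By minimality, $\mathfrak d=\mathfrak d^2$. If $\alpha\colon X\to\mathbf 1$ generates $\mathfrak d$, this means that $\alpha=(\alpha\otimes\alpha)\delta=\alpha\circ(1\otimes\alpha)\delta$ for some $\delta$. The ideal $\mathfrak r(X,X)$ contains no non-zero idempotent, so $(1\otimes\alpha)\delta$ is nilpotent. Hence $\alpha=0$. ∎

### 1.2. The tensor category of a cell

Let $G$ be a finite $2$-group. Fix a self-dual module $X_0$ having all the $k^{G/Q}$ as summands. Let $\mathcal A$ be the category of summands of direct sums of its tensor powers. Any given finite set of modules lies in such a category.

**Definition 1.2.1.** Let $\langle W\rangle$ consist of the summands of the modules $W\otimes X$ with $X\in\mathcal A$. Two indecomposables are in the same *cell* if $\langle W\rangle=\langle W'\rangle$. We write $W'\prec W$ if $\langle W'\rangle\subsetneq\langle W\rangle$.

For $W$ indecomposable, $\mathfrak I_W$ consists of the morphisms $f$ such that $\mathrm{id}_W$ factors through no $f\otimes X$. This is a tensor ideal because $\operatorname{End}(W)$ is local.

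**Theorem 1.2.2.** *For each indecomposable $W$ in $\mathcal A$ there is a finitely generated tensor category $\mathcal D_W$ of moderate growth with enough projectives, and a monoidal functor $F_W\colon\mathcal A\to\mathcal D_W$ with kernel $\mathfrak I_W$, having the following properties.*

1. *$F_W(X)\neq0$ if and only if $W\in\langle X\rangle$.*
2. *The projectives are the images of the objects of $\langle W\rangle$.*
3. *$F_W$ is surjective on $\operatorname{Hom}(X,Y)$ if $X$ or $Y$ is in $\langle W\rangle$. In particular, if $F_W(X)$ has a non-zero projective summand then $X$ has a summand in the cell of $W$.*

*Proof.* Let $\mathcal B=\mathcal A/\mathfrak I_W$, and let $\mathcal P$ be the image of $\langle W\rangle$. Let $\mathcal M$ be the category of contravariant linear functors from $\mathcal P$ to vector spaces. Day convolution of functors on $\mathcal B$ satisfies $(X\otimes L)(Y)=L(X^*\otimes Y)$ for $X\in\mathcal B$. Since $\mathcal P$ is an ideal, it descends to a right exact tensor product on $\mathcal M$, and tensoring with an object of $\mathcal B$ is exact.

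Set $F_W(X)=\mathcal B(-,X)$. Part (3) follows from Yoneda's lemma and duality. We now omit $F_W$ from the notation.

*Step 1: $\mathbf 1$ is simple.* Let $X\to\mathbf 1$ be non-zero. The ideal it generates contains $\mathrm{id}_W$, and so every map from an object of $\mathcal P$ to $\mathbf 1$ factors through it. This proves simplicity. Let $\pi\colon P\to\mathbf 1$ be the projective cover, and let $\iota\colon\mathbf 1\to P^*$ be its dual.

*Step 2: objects of $\mathcal P$ are injective.* The functor $D=\mathcal B(\mathbf 1,-)^*$ is the simple quotient of $P^*$. For $X\in\mathcal P$ we have $\operatorname{Hom}(L,X\otimes D)=L(X)^*$. So $X\otimes D$ is injective, $P\otimes D$ contains $\mathbf 1$, and the internal endomorphism object of $D$ is $\mathbf 1$.

Suppose that $D\otimes D=0$, and let $K$ be the kernel of $P^*\to D$. Then $K\otimes D\to P^*\otimes D$ is surjective. Consider the $n$ projections
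$$(P^*)^{\otimes n}\to\bigl((P^*)^{\otimes(n-1)}\otimes D\bigr)^{\oplus n}.$$
The image of $K\otimes\dots\otimes P^*\otimes\dots\otimes K$ is the corresponding summand of the target, so this map is surjective. It follows by induction that $\mathbf 1$ has multiplicity at least $n!$ in $(P\otimes P^*)^{\otimes n}$. But this multiplicity is $\dim\mathcal B(P,(P\otimes P^*)^{\otimes n})$, which is at most exponential in $n$.

Thus $D\otimes D\ne0$, and it has a non-zero map to some $X\otimes D$ with $X\in\mathcal P$. The adjoint map $X^*\otimes D\to\mathbf 1$ is surjective. So each $Y\in\mathcal P$ is a summand of the injective object $Y\otimes X^*\otimes D$.

*Step 3: if $f\colon X\to Y$ is in $\mathcal B$ and $Z\in\mathcal P$, then $Z\otimes f$ splits.* Regard $f$ as a map $\mathbf 1\to Y\otimes X^*$, and suppose that it is non-zero in the cokernel of $f\otimes f^*$. By Step 2, $\iota$ extends to this cokernel. The extension corresponds to a map $\phi\colon Y\to X\otimes P^*$ with $(f\otimes1)\phi f=0$, such that $a=\phi f$ has partial trace $\iota$.

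Then $(a\otimes1)a=0$. For a permutation $w$, the partial trace of $wa^{\otimes n}$ over $X^{\otimes n}$ is therefore zero unless $w=1$, when it is $\iota^{\otimes n}\neq0$. Hence $n!\leqslant(\dim X)^{2n}$ for all $n$, which is absurd.

So $f\pi$ factors through $f\otimes f^*$. Since $\pi\otimes Z$ has a section, we obtain $g$ with $(Z\otimes f)g(Z\otimes f)=Z\otimes f$.

*Step 4.* Let $\mathcal D_W$ consist of the finitely presented functors. The functor $P\otimes-$ is exact and faithful, and by Step 3 it takes $\mathcal D_W$ into $\mathcal P$. Hence the tensor product on $\mathcal D_W$ is exact. If $L$ is the kernel of a map in $\mathcal D_W$, then $P\otimes P\otimes L\in\mathcal P$, so $L$ is finitely generated. Hence $\mathcal D_W$ is abelian. It is rigid, since each object is a cokernel of a map of dualisable objects.

Finally, the length of $L$ is at most the number of summands of $P\otimes L$. This gives finite length and moderate growth. ∎

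### 1.3. Three types of tensor category

Let $C=\langle\sigma\rangle$ have order two, and set $y=1+\sigma$. For an object $V$ with $C$-action in a tensor category, write
$$Z(V)=\operatorname{Ker}y,\qquad J(V)=\operatorname{Im}y,\qquad \mathsf H(V)=Z(V)/J(V).$$
The functor $\mathsf H$ is monoidal. Let $\square X$ be $X\otimes X$ with $\sigma$ exchanging the factors.

The *Frobenius functor* $\operatorname{Fr}X=\mathsf H(\square X)$ is additive and monoidal [EO]. A short exact sequence $0\to X'\to X\to X''\to0$ filters $\square X$ by $\square X'$, an induced object, and $\square X''$. So there is a periodic exact sequence
$$\cdots\to\operatorname{Fr}X'\to\operatorname{Fr}X\to\operatorname{Fr}X''\to\operatorname{Fr}X'\to\cdots.\tag{1.3.1}$$

**Proposition 1.3.2.** *A finitely generated tensor category $\mathcal D$ of moderate growth with enough projectives has one of the following types.*

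- *Type I: $\operatorname{Fr}$ kills the projectives.*
- *Type II: $\mathcal D=\operatorname{Rep}\mathcal G$, where $\mathcal G^0_{\rm red}$ is a torus and $\mathcal G$ contains $\alpha_2$.*
- *Type III: $\mathcal D=\operatorname{Rep}\mathcal G$, where $\mathcal G^0$ is diagonalisable.*

*Proof.* Tensoring with a projective splits every morphism. So an additive monoidal functor which kills a non-zero morphism kills all projectives.

Outside type I, $\operatorname{Fr}$ is therefore faithful, and hence exact [CEO, §3.3]. By [CEO, Theorem 1.1], exactness of $\operatorname{Fr}$ and moderate growth imply in characteristic two that $\mathcal D=\operatorname{Rep}\mathcal G$. The quotient of $\mathcal G$ by a large Frobenius kernel is smooth and has a non-zero projective module, so its identity component is a torus [Do]. A connected group scheme containing no $\alpha_2$ is diagonalisable [DG, IV §3]. ∎

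## Chapter 2. Separable rings in stable categories

### 2.1. Patching

Let $\mathcal D$ be a non-semisimple tensor category of moderate growth with enough projectives. Its stable category $\mathcal T$ is $D^b(\mathcal D)$ modulo the perfect complexes. We regard it as a monoidal stable $\infty$-category, with ind-completion $\mathbf T$.

We write $\pi_0X=\operatorname{Hom}(\mathbf 1,X)$, and $I(R)$ for the Boolean ring of idempotents of $\pi_0R$. The functor $I$ preserves limits of commutative algebras, by Theorem 1.1.3 applied to $\mathbf 1^2$.

Given $N\in\mathcal T$, let $U$ be the localisation of $\mathbf 1$ away from the thick ideal generated by $N$. Let $\Lambda$ be the completion of $\mathbf 1$ at this ideal. Each $A\in\mathcal T$ is the pullback of $U\otimes A$ and $\Lambda\otimes A$ over $U\otimes\Lambda\otimes A$; see [MNN].

**Lemma 2.1.1.** *Let $A$ be a separable ring in $\mathcal T$. If $U\otimes A\cong U^d$ and $\Lambda\otimes A\cong\Lambda^d$ as algebras, then $A\cong\mathbf 1^d$.*

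*Proof.* We first show that the connecting map $\partial\colon\pi_0(U\otimes\Lambda)\to\operatorname{Ext}^1_{\mathcal D}(\mathbf 1,\mathbf 1)$ is zero.

Given $a$ in its source, glue $U^n$ to $\Lambda^n$ by $1+a\nu$, where $\nu$ is a nilpotent Jordan block. The resulting objects $E_n$ fit into triangles $E_{n-1}\to E_n\to\mathbf 1$, and the map $E_{n-1}\to\mathbf 1$ takes the class of this triangle to $\partial a$. Realise these triangles successively as extensions in $\mathcal D$. If $\partial a\ne0$, then by induction $E_n$ has length $n$ and top $\mathbf 1$. This is impossible for large $n$, since the projective cover of $\mathbf 1$ has finite length.

So each idempotent of $U\otimes\Lambda$ is $a+b$, with $a\in\pi_0U$ and $b\in\pi_0\Lambda$. The pair $(a^2+a,b^2+b)$ comes from $\pi_0\mathbf 1=k$. Adding a scalar to $a$ and $b$, we may make both idempotent. Hence
$$0\to\mathbb F_2\to I(U)\oplus I(\Lambda)\to I(U\otimes\Lambda)\to0$$
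is exact. Also $I(\Lambda)$ is finite, since it acts faithfully on $N$.

The two splittings of $U\otimes\Lambda\otimes A$ differ by a matrix $\gamma$ of idempotents. Let $B$ be a finite subring of $I(U\otimes\Lambda)$ containing the entries of $\gamma$ and the image of $I(\Lambda)$. Let $B'$ be its preimage in $I(U)$. Then $\dim B'+\dim I(\Lambda)=\dim B+1$. So the kernel of
$$(1,\gamma)\colon B'^{\,d}\oplus I(\Lambda)^d\to B^d$$
has dimension at least $d$, and $A$ is a product of at least $d$ non-zero factors.

The ranks of a factor over $U$ and over $\Lambda$ are locally constant and agree over $U\otimes\Lambda$. Since $I(\mathbf 1)=\mathbb F_2$, they are constant. So there are exactly $d$ factors, each of rank one. ∎

**Lemma 2.1.2.** *If $A\to B$ is a map of separable rings in $\mathcal T$ and the multiplication $B\otimes_AB\to B$ is an isomorphism, then $B$ is a direct factor of $A$.*

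*Proof.* The $A$-module $B$ is a summand of $A\otimes B$, and so is dualisable. The fibre $F$ of $A\to B$ satisfies $B\otimes_AF=0$. So there are no $A$-module maps in either direction between $B$ and shifts of $F$. ∎

Suppose that $\mathcal D$ contains $\operatorname{Rep}\Gamma$, with $\Gamma$ finite. For $\Delta\leqslant\Gamma$, the $k^{\Gamma/\Delta}$-modules form a tensor category $\mathcal D_\Delta$. We refer to base change as restriction to $\Delta$.

**Lemma 2.1.3.** *Suppose that $\mathcal D_1$ is not semisimple. Let $A$ be a separable ring in $\mathcal T$, and let $\Sigma$ be the $\Gamma$-set of points of $A{\downarrow_1}$. Suppose that, for every $\Delta\leqslant\Gamma$, a factor of $A{\downarrow_\Delta}$ is split whenever $\Delta$ acts trivially on the corresponding subset of $\Sigma$. Then $A\cong k^\Sigma$.*

*Proof.* Use induction on $|\Gamma|$. Suppose that $p\in\Sigma$ has stabiliser $\Delta\neq\Gamma$. Then $A{\downarrow_\Delta}\cong k^\Sigma$, so $p$ gives a ring map $A\to B=k^{\Gamma/\Delta}$.

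The ring of functions on a transitive $\Delta$-set has $\pi_0=k$. Considering graphs, we see that stable ring maps between rings of functions come from maps of sets. Thus the restriction of $A\to B$ to $\Delta$ comes from the inclusion of the orbit of $p$.

So the map of $B$-modules $B\otimes_AB\to B$ is an isomorphism after tensoring with $B$, and hence is an isomorphism. By Lemma 2.1.2 we may split off $B$. After removing all the non-trivial orbits, we are left with a split ring. ∎

### 2.2. A projective line

We shall treat an object $V$ with $C$-action as a sheaf on a projective line. Its fibre at zero is $V$, and its fibre at infinity is $\mathsf H(V)$.

Let $Z_n(V)$ be the truncation $\tau_{\leqslant n}$ of the complex $V\xrightarrow{y}V\xrightarrow{y}\cdots$ starting in degree zero. Let $Z_\infty(V)$ be the colimit of these in $\operatorname{Ind}D^b(\mathcal D)$. The functor $Z_\infty$ is right adjoint to the trivial action functor, so $Z_\bullet$ is a lax monoidal functor to filtered objects.

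We have $\mathcal O=Z_\infty(\mathbf 1)=\mathbf 1\otimes k[t]$, where $k[t]$ denotes the cochains on $BC$ and $t$ has degree one. Every $V$ is an extension of two objects with trivial action. It follows that $Z_\infty$ is monoidal as a functor to $\mathcal O$-modules, and that $Z_\infty(V)\otimes_{\mathcal O}\mathbf 1=V$.

Now pass to $U$-modules in $\mathbf T$, allowing the case $U=\mathbf 1$, and write $\mathbf 1$ for the unit there. Inverting $t$ and completing the filtration gives a lax monoidal functor $\hat Z_\bullet$. Explicitly, $\hat Z_n(V)$ is the limit over $m$ of the truncations $\tau_{[-m,n]}$ of the doubly infinite complex. For all $n\in\mathbb Z$ we have $\hat Z_n/\hat Z_{n-1}=\mathsf H(V)[-n]$. Writing $\hat Z_\infty$ for the colimit, we have a triangle
$$J(V)\to Z_\infty(V)\to\hat Z_\infty(V)/\hat Z_{-1}(V).\tag{2.2.1}$$
We set $\hat{\mathcal O}_\bullet=\hat Z_\bullet(\mathbf 1)$. Thus $\hat{\mathcal O}_0=\mathbf 1[[t^{-1}]]$ and $\hat{\mathcal O}_\infty=\mathbf 1((t^{-1}))$.

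Fix a non-zero projective $P$. Let $A$ be a separable ring in $\mathcal T$, represented by an object of $\mathcal D$ without projective summands.

For $P'$ projective, $\square(X\oplus P')$ and $\square X$ differ by summands in the ideal generated by $\square P$. So modulo this ideal, $\square$ is a monoidal functor on the stable category, and $\square A$ is a separable ring. Let $e\colon\mathbf 1\to\square A$ represent the idempotent $e(1,\sigma)$. On the underlying ring $A\otimes A$, it cuts out the diagonal factor $A$.

**Lemma 2.2.2.** *Suppose that $U\otimes\operatorname{Fr}P=0$ and $U\otimes\operatorname{Fr}A\cong U^d$ as algebras. Then $\hat Z_\bullet(\square A)\cong\hat{\mathcal O}_\bullet^{\,d}$ as rings in the homotopy category of filtered $\hat{\mathcal O}_\bullet$-modules, and $e$ maps to $1$.*

*Proof.* The functor $\hat Z_\bullet$ kills the ideal generated by $\square P$. So $\hat Z_\bullet(\square A)$ is a complete filtered homotopy commutative ring.

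The successive obstructions to lifting an idempotent from $\hat Z_0/\hat Z_{-1}$ obey the Leibniz rule. They vanish because an idempotent is its own square. The lifted idempotents are unique, and they define a map from $\hat{\mathcal O}_\bullet^{\,d}$ which is an isomorphism on associated graded objects.

Since $\sigma$ acts trivially on $\mathsf H$, the idempotent $e$ lifts $1$, and so equals $1$. ∎

### 2.3. Differential operators

**Proposition 2.3.1.** *In the situation of Lemma 2.2.2, suppose also that $U\otimes Z_\infty(\square P)=0$. Then $U\otimes A\cong U^d$ as algebras.*

*Proof.* Now $Z_\infty(\square A)$ is a separable $\mathcal O$-algebra. Its factor $B=eZ_\infty(\square A)$ satisfies $B\otimes_{\mathcal O}\mathbf 1=A$. By (2.2.1), the fibre $J'$ of
$$f\colon B\to(\hat{\mathcal O}_\infty/\hat{\mathcal O}_{-1})^d$$
is a summand of $J=J(\square A)$. We claim that $J'=0$.

The group $BC$ acts on itself by translation. So it acts on $\mathcal O$, on $\hat{\mathcal O}_\infty$, and on the category of $\mathcal O$-modules. The loop $\sigma\in\pi_1(BC)$ acts on $Z_\infty(V)$ through the automorphism $\sigma$ of $V$. In particular it acts trivially on $B$.

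By Theorem 1.1.3, separable $\mathcal O$-algebras form an ordinary category. So $B$ is a homotopy fixed point, which means that the action of $BC$ on $\mathcal O$ extends to $B$. The algebra map $B\to\hat{\mathcal O}_\infty^{\,d}$ is equivariant, because the space of such maps is discrete and $BC$ is connected.

The algebra $H_*(BC;k)$ has a basis $\partial_i$, acting on $k[t^{\pm1}]$ by $\partial_it^n=\binom ni t^{n-i}$. Together with $t$, it generates the ring of differential operators on $k[t]$. This graded ring therefore acts on $B$ in the homotopy category, compatibly with the map to $\hat{\mathcal O}_\infty^{\,d}$.

Let $q$ be a power of two. Every $k[t^q]$-linear endomorphism of $k[t]$ is a differential operator. In particular this holds for the matrix units $E_{ij}$ with respect to the basis $1,t,\dots,t^{q-1}$. On $k[t^{\pm1}]$ they preserve both $k[t]$ and $t^{-1}k[t^{-1}]$.

The object $\hat{\mathcal O}_\infty$, its operators, and its projection to $\hat{\mathcal O}_\infty/\hat{\mathcal O}_{-1}$ all come functorially from the graded vector space $k[t^{\pm1}]$. So $f$ commutes with the $E_{ij}$. It is thus a direct sum of $q$ shifts of a single map, and
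$$J'\cong\bigoplus_{i=0}^{q-1}J''[-i].$$
If $J'\ne0$, then $J''$ is non-zero and dualisable, so $J''^{\otimes q}\neq0$. The $q!$ permutations of the factors of $J^{\otimes q}$ are then linearly independent. For large $q$ this contradicts moderate growth, and the claim follows.

By the claim, the pullback of $B$ and $\hat{\mathcal O}_0^{\,d}$ over $\hat{\mathcal O}_\infty^{\,d}$ maps isomorphically to $(\hat{\mathcal O}_0/\hat{\mathcal O}_{-1})^d=\mathbf 1^d$. So the $d$ coordinate idempotents come from $B$. They define a map $\mathcal O^d\to B$ whose composite with $f$ is an isomorphism. Hence $B\cong\mathcal O^d$ and $A\cong\mathbf 1^d$. ∎

### 2.4. Periodic objects

In this section $\mathcal D$ has type I. By (1.3.1), $\operatorname{Fr}\colon\mathcal T\to\mathcal D$ is homological and $\operatorname{Fr}(\mathbf 1[1])\cong\mathbf 1$. The object
$$N=Z(\square P)=J(\square P)=Z_\infty(\square P)$$
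satisfies $N\cong N[1]$.

Suppose that $\operatorname{Fr}A\cong\mathbf 1^d$. Proposition 2.3.1 splits $A$ away from $N$, and we must now split it over the completion $\Lambda$ at $N$. We use Section 2.2 with $U=\mathbf 1$. By Lemma 2.2.2, taking the coefficient of $t^i$ gives maps $c_i\colon Z_n(\square A)\to\mathbf 1^d[-i]$.

**Lemma 2.4.1.** *We have $\operatorname{Fr}(c_i)=0$ for $i<0$.*

*Proof.* We omit $\square A$ from the notation. The $\operatorname{Fr}(c_i)$ define a multiplicative map from $\operatorname{Fr}Z_0$ to $k^d[[t^{-1}]]$. Its image is a finite dimensional subalgebra, and so consists of constants. This proves the case $n=0$.

The restriction of $c_{-1}$ to $J$ is the class of $0\to\mathsf H\to\operatorname{Coker}y\to J\to0$. So $\operatorname{Fr}\mathsf H\to\operatorname{Fr}\operatorname{Coker}y$ is injective. Since $A\cong A^*$, duality shows that $\operatorname{Fr}Z_0\to\operatorname{Fr}\mathsf H$ is surjective.

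Hence $\operatorname{Fr}Z_n$ is the sum of the images of $\operatorname{Fr}Z_{n-1}$ and $t^n\operatorname{Fr}Z_0$. Now use induction on $n$. ∎

For a periodic object $T$ of $\mathcal T$, set
$$\mathcal E(X)=\operatorname{Hom}^*(T,T\otimes X),\qquad\mathcal E=\mathcal E(\mathbf 1).$$
Let $\theta\in\mathcal E$ be a unit of positive degree. Over $\bar{\mathbb F}_2$, automorphisms of finite dimensional spaces have finite order. So any two choices of $\theta$ have a common power, and we may suppose that $\theta$ is central in $\mathcal E$ and $\mathcal E(A)$. Replacing $\theta$ by a power does not affect what follows.

Let $\mathbb K$ be the graded field of fractions of $k[\theta^{\pm1},t]$, with completions $\mathbb K_0$ and $\mathbb K_\infty$ at $t=0$ and $t=\infty$. Set $\mathcal R(V)=\mathcal E(Z_\infty V)\otimes_{k[\theta^{\pm1},t]}\mathbb K$. Let $V^{tC}=V^{hC}[t^{-1}]$, with the homotopy fixed points formed in $\mathbf T$.

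**Lemma 2.4.2.** *There are natural multiplicative isomorphisms*
$$\mathcal R(V)\otimes\mathbb K_0\cong\mathcal E(V^{tC}),\qquad\mathcal R(V)\otimes\mathbb K_\infty\cong\mathcal E(\hat Z_\infty V).$$
*For $\mathcal R=\mathcal R(\square A)$ they become*
$$\mathcal R\otimes\mathbb K_0\cong\mathcal E(A)((t)),\qquad\mathcal R\otimes\mathbb K_\infty\cong\mathcal E^d((t^{-1})).$$

*Proof.* The functors $Z_\infty$, $(-)^{tC}$ and $\hat Z_\infty$ take short exact sequences to triangles. For the last, note that the errors caused by truncation lie in the end degrees, and disappear in the limit. So for the first statement we may assume that $C$ acts trivially. It then holds because $\mathcal E(V)$ is free of finite rank over $k[\theta^{\pm1}]$.

Lemma 2.2.2 gives the formula at infinity, and shows that $e=1$ in $\mathcal R$. In $\operatorname{Fun}(BC,\mathbf T)$ the ring $\square A$ is separable. By Theorem 1.1.3, its factor $e\square A$ is $A$ with the trivial action. This gives the formula at zero. ∎

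**Proposition 2.4.3.** *We have $\Lambda\otimes A\cong\Lambda^d$ as algebras.*

*Proof.* Join two indecomposable summands of $N$ when their tensor product is non-zero in $\mathcal T$. Let $N_1$ be the sum of those connected by a path to a summand not killed by $\operatorname{Fr}$. Let $N_2$ be the sum of the rest. Then $N_1\otimes N_2=0$ and $\operatorname{Fr}N_2=0$, so we may treat the two completions separately.

We shall construct, for $T=N_i\otimes X$, isomorphisms of rings under $\mathcal E((t))$
$$\mathcal E^d((t))\cong\mathcal E(A)((t)).\tag{2.4.4}$$
They will be compatible with isomorphisms of $T$, and with tensoring $T$ by another object.

*The case $N_1$.* Call $T$ *rational* if the coordinate idempotents $e_j\in\mathcal E^d((t^{-1}))$ lie in $\mathcal R$. In that case $\mathcal R\cong\mathcal E^d\otimes\mathbb K$, and completing at zero gives (2.4.4). Rationality passes to direct sums and from $T$ to $T\otimes X$. So it suffices to prove it for the indecomposable summands $T$ of $N_1$. For these, every proper graded ideal of $\mathcal E$ is nilpotent.

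Suppose first that $\operatorname{Fr}T\neq0$. The space $\mathcal E(J(\square A))$ is finite dimensional in each degree. So by (2.2.1), some homogeneous $s\in\mathcal E(Z_\infty(\square A))$ has polynomial part $pe_j$, with $0\neq p\in k[\theta^{\pm1},t]$. By Lemma 2.4.1, its other coefficients lie in the kernel of $\operatorname{Fr}$, which is a nilpotent ideal. Since $e_j$ is central, $(s/p)^{2^n}=e_j$ for large $n$. Thus $T$ is rational.

Suppose next that $T\otimes T'$ is non-zero and rational. The map $\mathcal R_T\to\mathcal R_{T\otimes T'}$ has nilpotent kernel after completion at infinity. By linear algebra over $\mathbb K$, the image of $e_j$ is the image of some $r\in\mathcal R_T$. Again $r^{2^n}=e_j$ for large $n$, so $T$ is rational. Following paths gives the result for all summands of $N_1$.

*The case $N_2$.* The functor $Y\mapsto\mathcal E((\square Y)^{tC})$ is lax monoidal. It is homological on $\mathcal T$, by the filtration used for (1.3.1). It kills $N_1\otimes Y$ because $T\otimes N_1=0$. It kills $N_2\otimes Y$ by Lemma 2.4.2, because $\operatorname{Fr}(N_2\otimes Y)=0$.

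So this functor factors through the localisation away from $N$. There $A\cong\mathbf 1^d$, by Proposition 2.3.1. Applying the functor to this isomorphism gives (2.4.4).

*Conclusion.* Take $T=N_i\otimes(\mathbf 1\oplus A)$. The centre of $\mathcal E(A)$ is a finite product of graded local rings, so central idempotents of $\mathcal E(A)((t))$ are constant. Thus (2.4.4) gives central idempotents $e_j\in\mathcal E(A)$ with $\mathcal E\cong e_j\mathcal E(A)$.

These decompose the $A$-module $T\otimes A$ as $\bigoplus Y_j$. Compatibility with $T\otimes T$ shows that $Y_j\otimes_AY_l=0$ for $j\ne l$. So the completion of $A$ at $N_i$ is the product of its completions at the $Y_j$.

The map $N_i\to e_j(N_i\otimes A)$ is between summands of $T$, and induces an isomorphism on $\operatorname{Hom}(T,-)$. It is therefore an isomorphism. So each factor is the completion of $\mathbf 1$. ∎

**Theorem 2.4.5.** *If $\mathcal D$ has type I, then every separable ring in $\mathcal T$ is isomorphic to a ring $k^\Sigma$ from a subcategory $\operatorname{Rep}\Gamma$ of $\mathcal D$.*

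*Proof.* If $\operatorname{Fr}A$ is split then so is $A$, by Propositions 2.3.1 and 2.4.3 and Lemma 2.1.1.

In general, write $\operatorname{Fr}A=k^\Sigma$ using Lemma 1.1.2(4). The categories $\mathcal D_\Delta$ have type I, and $\operatorname{Fr}$ commutes with restriction. So $A{\downarrow_1}$ is split, with $\Gamma$-set of points $\Sigma$, and Lemma 2.1.3 applies. ∎

## Chapter 3. Group schemes

### 3.1. Varieties

Let $A$ be a separable ring in the stable module category of a finite group scheme $K$. We use finite generation of cohomology [FS], and the fact that thick ideals are determined by their support [BIKP].

**Lemma 3.1.1.** *Let $K'\leqslant K$, and let $\Lambda$ be the completion at the ring of functions $R=k[K/K']$. Restriction identifies $I(\Lambda\otimes A)$ with $I(A{\downarrow_{K'}})$ if $K/K'$ is infinitesimal, and with its $K$-invariant part if $K'$ is normal. If these idempotents split $A{\downarrow_{K'}}$, they split $\Lambda\otimes A$.*

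*Proof.* The ring $\Lambda\otimes A$ is the totalisation of $R^{\otimes(\bullet+1)}\otimes A$ [MNN]. So $I(\Lambda\otimes A)$ is the equaliser of $I(R\otimes A)\rightrightarrows I(R\otimes R\otimes A)$.

In the infinitesimal case $R\otimes R\to R$ has nilpotent kernel, and the two maps agree. In the normal case, the equaliser consists of the invariants. The last statement holds because tensoring with $R$ detects isomorphisms of complete objects. ∎

Let $X=\operatorname{Proj}H^*(K,k)$ and $\tilde X=\operatorname{Proj}\bigoplus_{n\geqslant0}\hat H^n(K,A)$. There is a finite map $\tilde X\to X$. A subgroup $K'$ isomorphic to $\alpha_2$ or $\mathbb Z/2$ gives a closed point $\xi\in X$. The stable category of $K'$ is that of vector spaces, so $A{\downarrow_{K'}}$ is split.

**Lemma 3.1.2.**

1. *Idempotents of $A$ correspond to open and closed subsets of $\tilde X$.*
2. *If $K$ is infinitesimal, the fibre of $\tilde X$ over $\xi$ is the set of points of $A{\downarrow_{K'}}$. If $K$ is a finite group and $K'$ is central, it is the set of $K$-orbits of such points.*

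*Proof.* For homogeneous $\zeta\in H^*(K,k)$ of positive degree, $\pi_0A[\zeta^{-1}]$ is the ring of functions on the corresponding affine open subset of $\tilde X$. The ring $A$ is the limit of these localisations over a finite cover and its intersections. This gives (1).

The module $k[K/K']$ generates the same thick ideal as a Koszul object at $\xi$. So $\pi_0(\Lambda\otimes A)$ is the completion of the functions on $\tilde X$ along the fibre. Now (2) follows from Lemma 3.1.1. ∎

**Lemma 3.1.3.** *If $K$ has a central subgroup $\alpha_2$, then $A\cong k^\Sigma$ for a $K/K^0$-set $\Sigma$.*

*Proof.* Let $x$ span the Lie algebra of this subgroup. It acts on $A$ as a derivation, and so is zero in the stable category. Twist the symmetry of $\operatorname{Rep}K$ by the triangular structure $1+x\otimes x$. Then $A$ is still commutative.

The twisted symmetry acts freely on the tensor square of $k[x]/(x^2)$, so the twisted category has type I. By Theorem 2.4.5, $A$ is stably isomorphic to a separable ring in that category. On this ring $x$ again acts as zero, so it is an ordinary étale algebra with $K$-action. ∎

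### 3.2. Restricted Lie algebras

Let $\mathfrak g$ be a finite dimensional restricted Lie algebra, and $\mathcal N(\mathfrak g)=\{x\mid x^{[2]}=0\}$. By [SFB], the variety $X=X_{\mathfrak g}$ is the projectivisation of $\mathcal N(\mathfrak g)$, up to a finite bijective map which is natural in $\mathfrak g$.

**Lemma 3.2.1.**

1. *Two elements of $\mathcal N(\mathfrak g)$ generate a restricted subalgebra which is nilpotent of class at most two.*
2. *If $\mathfrak d$ is nilpotent, every separable ring in its stable category is split.*
3. *If $\mathcal N(\mathfrak g)\neq0$, a finite $2$-group $S$ acting on $\mathfrak g$ fixes a non-zero element of $\mathcal N(\mathfrak g)$.*

*Proof.* (1) If the elements are $x$ and $x'$, then $z=[x,x']$ commutes with both. The subalgebra is spanned by $x,x',z,z^{[2]},\dots$.

(2) There is a central torus $\mathfrak t$ with $\mathfrak d/\mathfrak t$ unipotent. Toral elements act on $A$ as idempotent derivations, so the non-zero weight spaces are projective. We may therefore replace $\mathfrak d$ by $\mathfrak d/\mathfrak t$. This is zero or has a central $\alpha_2$, so Lemma 3.1.3 applies.

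(3) By induction on $|S|$, using the fixed subalgebra of a central involution, we may assume that $S=\langle g\rangle$ has order two. Take $0\neq x\in\mathcal N(\mathfrak g)$, and let $\mathfrak d$ be generated by $x$ and $gx$. The fixed subalgebra of $\mathfrak d/\mathfrak t$ is non-zero and unipotent, so it meets $\mathcal N(\mathfrak d/\mathfrak t)$ non-trivially. The map $\mathcal N(\mathfrak d)\to\mathcal N(\mathfrak d/\mathfrak t)$ is bijective, so we obtain a fixed element of $\mathcal N(\mathfrak d)$. ∎

**Proposition 3.2.2.** *Every separable ring $A$ in the stable category of $\mathfrak g$ is split.*

*Proof.* We may assume that $X$ has a closed point $x_0$. Let $\Sigma$ be the fibre of $\tilde X$ over it.

Let $\mathfrak d$ be a restricted subalgebra of class at most two containing $x_0$. By Lemma 3.1.2, $X_{\mathfrak d}$ is connected, and $\tilde X_{\mathfrak d}$ maps homeomorphically to the preimage of $X_{\mathfrak d}$ in $\tilde X$. By Lemma 3.2.1(2), each connected component of this preimage contains exactly one point of $\Sigma$, and maps bijectively to $X_{\mathfrak d}$.

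Given a closed point $\tilde x\in\tilde X$ over $x$, apply this to the subalgebra generated by $x$ and $x_0$. Let $\phi(\tilde x)\in\Sigma$ be the point in the same component as $\tilde x$. Any larger $\mathfrak d$ gives the same answer.

We claim that $\phi$ is locally constant. It suffices to show that it is constant along any map $c\mapsto\tilde x_c$ from a smooth connected projective curve $Y$. The subalgebra generated by $x_c$ and $x_0$ at the generic point extends to a subbundle of $\mathfrak g\times Y$. Its fibres $\mathfrak d_c$ are restricted subalgebras of class at most two containing $x_c$ and $x_0$. The variety
$$\{(c,\tilde v)\in Y\times\tilde X\mid v\in X_{\mathfrak d_c}\}$$
is proper over $Y$. The constant sections indexed by $\Sigma$ meet each component of each closed fibre exactly once. So its Stein factorisation is the disjoint union of these sections. The section $c\mapsto\tilde x_c$ lies over one of them, which proves the claim.

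By Lemma 3.1.2, $A$ is a product of factors indexed by $\Sigma$. Each factor has exactly one point on every subgroup $\alpha_2$. The cone of its unit has empty support, and so is zero. ∎

### 3.3. Categories of type II

We write $K_r$ for the $r$th Frobenius kernel of $K$.

**Proposition 3.3.1.** *Let $K=K^0\rtimes S$ be a finite group scheme with $S$ a $2$-group. Suppose that $A{\downarrow_S}\cong k^d$, and that $A{\downarrow_{K_1}}\cong k^d$ with $K$-invariant idempotents. Then $A\cong k^d$.*

*Proof.* Use induction on $|K|$. We may assume that $K^0\neq1$. Set $R_1=k[K/K_1]$ and $R_2=k[K/S]$, and form $U$ and $\Lambda$ from $N=R_1\oplus R_2$.

The module $R_1\otimes R_2$ is projective, so $\Lambda$ is the product of the two completions. By Lemma 3.1.1, $\Lambda\otimes A\cong\Lambda^d$.

Frobenius identifies $K/K_1$ with the Frobenius twist of a proper subgroup $K'$ containing $S$. The functor $\operatorname{Fr}$ restricts to $K'$, twists, and inflates. Projective $K/K_1$-modules are killed by $U$, and $A{\downarrow_{K'}}\cong k^d$ by induction. So $U\otimes\operatorname{Fr}P=0$ and $U\otimes\operatorname{Fr}A\cong U^d$.

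The multiplication $\square R_2\to R_2$ is $C$-equivariant and has nilpotent kernel. So $\square R_2$ is filtered by $R_2$-modules, and $U\otimes Z_\infty(\square R_2)=0$. Taking $P=R_2\otimes kK$, we get $U\otimes Z_\infty(\square P)=0$. Now apply Proposition 2.3.1 and Lemma 2.1.1. ∎

**Theorem 3.3.2.** *If $\operatorname{Rep}\mathcal G$ has type II, every separable ring $A$ in its stable category is $k^\Sigma$ for a $\mathcal G/\mathcal G^0$-set $\Sigma$.*

*Proof.* By Proposition 3.2.2, $A{\downarrow_{\mathcal G_1}}\cong k^d$. By Lemma 2.1.3, it suffices to show that $A$ is split when $\mathcal G$ fixes these $d$ points.

The points of a torus form a uniquely $2$-divisible group. So a Sylow $2$-subgroup of $\mathcal G/\mathcal G^0$ lifts to a subgroup $S$ of $\mathcal G$. By Lemma 3.2.1(3), $\mathcal G$ contains $\alpha_2\times S$. Lemma 3.1.3 then gives $A{\downarrow_S}\cong k^d$. Choose $r\geqslant1$ with $\mathcal G/\mathcal G_r$ smooth, and set $K=\mathcal G_r\rtimes S$. By Proposition 3.3.1, $A{\downarrow_K}\cong k^d$.

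The map $k\to k[\mathcal G/K]$ splits, by averaging first over the torus and then over an odd number of cosets. The resulting transfer shows that $\hat H^0(\mathcal G,A)\to\hat H^0(\mathcal G_1,A)=k^d$ is surjective. Lifting idempotents gives a ring map $k^d\to A$. Its cone is projective over $K$, and hence over $\mathcal G$. ∎

### 3.4. Categories of type III

Let $A$ be a separable ring in the stable category of a finite $2$-group $S$. By Lemma 1.1.2(1), two points of $A$ which agree on a non-trivial subgroup are equal.

**Lemma 3.4.1.** *If $1\neq Q\trianglelefteq S$, every $S$-invariant point of $A{\downarrow_Q}$ extends to $S$.*

*Proof.* By the uniqueness just noted, we may assume that $Q=\langle z\rangle$ is central of order two. We may also replace $A$ by $A^z$, since this does not change its restriction to $Q$.

The group $BQ$ acts on the stable category. As in Section 2.3, a separable ring on which $z$ acts trivially is a homotopy fixed point. So the operators $\partial_i$ act on its Tate cohomology, compatibly with the unit and with restriction to $Q$.

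First, such a ring $A'$ vanishes if $A'{\downarrow_Q}=0$. Indeed, by Lemma 3.1.2, some $\zeta\in H^n(S,k)$ restricts to $t^n$ and maps to zero in $\hat H^n(S,A')$. Then $1=\partial_n\zeta$ also maps to zero.

Now let $e_0$ be the idempotent of the given point. By Lemma 3.1.2, some $\zeta\in H^n(S,A)$ restricts to $e_0t^n$. Then $\partial_n\zeta\in\hat H^0(S,A)$ restricts to $e_0$. So $A$ has a factor $B$ with $B{\downarrow_Q}=k$, corresponding to $e_0$.

By the previous paragraph, the complement of the diagonal in $B\otimes B$ vanishes. So $B\cong k$ by Lemma 2.1.2. ∎

**Proposition 3.4.2.** *We have $A\cong k^\Sigma$ for an $S$-set $\Sigma$.*

*Proof.* Suppose that $A\neq0$, and let $E$ be minimal with $A{\downarrow_E}\neq0$. It is elementary abelian by Chouinard's theorem.

Suppose that $|E|>2$. Then every non-zero element of $H^1(E,\mathbb F_2)$ acts invertibly on $A{\downarrow_E}$, which is therefore periodic. So $H^*(E,k)\to\hat H^*(E,A)$ is not injective. Taking norms, the same is true with $\mathbb F_2$ in place of $k$. The kernel is closed under Steenrod squares by Theorem 1.1.3. Serre's theorem [Se] says that such a non-zero ideal contains a product of non-zero linear forms, which is a contradiction. So $|E|=2$, and $A{\downarrow_E}$ has a point.

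Order by extension the pairs $(Q,p)$, where $Q\ne1$ and $p$ is a point of $A{\downarrow_Q}$. We claim that maximal pairs which agree on a non-trivial subgroup are equal. If not, choose a counterexample $(Q_1,p_1)$, $(Q_2,p_2)$ with $D=Q_1\cap Q_2$ as large as possible. By Lemma 3.4.1, the common point on $D$ extends to its stabiliser in $N_S(D)$. A maximal pair containing this extension agrees with $p_i$ on $N_{Q_i}(D)>D$. It therefore equals both pairs, a contradiction.

Let $(Q,p)$ be maximal. By Lemma 3.4.1, its stabiliser in $S$ is $Q$. So for $g\notin Q$, it agrees with its conjugate by $g$ on no non-trivial subgroup. By the Mackey formula, the map $A\to B=k^{S/Q}$ given by $p$ satisfies $B\otimes_AB\cong B$. Split off $B$ by Lemma 2.1.2, and continue. ∎

**Theorem 3.4.3.** *If $\operatorname{Rep}\mathcal G$ has type III and $S=\mathcal G/\mathcal G^0$ is a $2$-group, then every separable ring $A$ in its stable category is $k^\Sigma$ for an $S$-set $\Sigma$.*

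*Proof.* We have $\mathcal G=\mathcal G^0\rtimes S$. Let $A'$ be the sum of the non-zero weight spaces of $A$. By Proposition 3.4.2, $A'{\downarrow_S}$ is a permutation module.

For an involution $g\in S$, the étale algebra $\hat H^0(\langle g\rangle,A)$ is graded by the characters of $\mathcal G^0$ fixed by $g$. This grading is an action of a connected group scheme, so it is trivial. Hence $\hat H^0(\langle g\rangle,A')=0$ for all such $g$, and $A'$ is projective. So $A$ is inflated from $S$, and Proposition 3.4.2 applies. ∎

## Chapter 4. Tensor products for finite 2-groups

### 4.1. Lifting separable rings

We return to the $2$-group $G$ and the category $\mathcal A$ of Section 1.2.

**Definition 4.1.1.** An indecomposable $W$ is *étale* if $\mathcal D_W=\operatorname{Rep}\mathcal G$ has type III. We then set $\Gamma_W=\mathcal G/\mathcal G^0$. It is *good* if, in addition, $\Gamma_W$ is a $2$-group and the cell of $W$ contains a module $k^{G/Q}$.

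**Proposition 4.1.2.** *Let $\mathfrak I$ be a tensor ideal of $\mathcal A$ such that every étale $W$ with $\mathrm{id}_W\in\mathfrak I$ is good. Then every separable ring $A$ in $\mathcal A/\mathfrak I$ is $k^\Sigma$ for a $G$-set $\Sigma$.*

*Proof.* Use induction on the number of modules $k^{G/Q}$ which vanish modulo $\mathfrak I$. Delete from $A$ the summands which vanish modulo $\mathfrak I$. Then $A\cong A^*$ as modules.

Consider the category generated by the tensor powers of $A$. Apply Lemma 1.1.4 to its quotient by those of its objects which vanish modulo $\mathfrak I$. We find structure maps for $A$ such that the errors in the axioms factor through a sum of indecomposables $W_1,\dots,W_r$. Each $W_i$ is a summand of a tensor power of $A$, and vanishes modulo $\mathfrak I$.

If $r=0$, then $A$ is an étale $k$-algebra with $G$-action, and we are done. Otherwise let $W$ be maximal among the $W_i$ for $\prec$. By Theorem 1.2.2, each $F_W(W_i)$ is projective or zero. So $F_W(A)$ is a separable ring in the stable category of $\mathcal D_W$. By the same theorem it has no non-zero projective summand.

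Suppose that $\mathcal D_W$ has type I or II. By Theorems 2.4.5 and 3.3.2, $F_W(A)$ lies in a subcategory $\operatorname{Rep}\Gamma$ with $\Gamma$ finite. Such a subcategory contains no non-zero projective object of $\mathcal D_W$: in type I because $\operatorname{Fr}$ is faithful on it, and in type II because $\alpha_2$ acts trivially. But $F_W(W)$ is a summand of a tensor power of $F_W(A)$, a contradiction.

So $W$ is étale, and hence good. By Theorem 3.4.3, we can make $F_W(A)$ a separable ring in $\mathcal D_W$ by adding to its structure maps morphisms which factor through projectives. By Theorem 1.2.2(3), these corrections lift to morphisms factoring through $\langle W\rangle$, which lie in $\mathfrak I$.

Thus the ring $A$ lifts to $\mathcal A/(\mathfrak I\cap\mathfrak I_W)$. The module $k^{G/Q}$ in the cell of $W$ is non-zero there, so the inductive hypothesis applies. ∎

The next lemma uses the argument showing that a projective summand in a tensor power makes the invariant $\gamma$ of [BS] smaller than the dimension.

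**Lemma 4.1.3.** *There is no infinite descending chain of étale modules.*

*Proof.* For étale $W$, set $\nu(W)=\dim F_W(X_0)$. Let $b_n$ be the number of summands of $W\otimes X_0^{\otimes n}$ in the cell of $W$. The indecomposable projectives of $\mathcal D_W$ have dimension at most $|\Gamma_W|$. So $b_n\geqslant\nu(W)^n/|\Gamma_W|$, and in particular $\nu(W)\leqslant\dim X_0$.

Let $W'\prec W$ be étale, and suppose that it is a summand of $X_0^{\otimes r}$. The non-projective part of $F_{W'}(X_0)^{\otimes r}$ has dimension at most $\nu(W')^r-1$. Each module in the cell of $W$ has non-projective image under $F_{W'}$. Hence
$$b_{rn}\leqslant(\nu(W')^r-1)^n\dim F_{W'}(W).$$
It follows that $\nu(W)<\nu(W')$. Since $\nu$ takes bounded integer values, chains are finite. ∎

**Theorem 4.1.4.** *Every étale module is good.*

*Proof.* By Lemma 4.1.3, we may choose a minimal counterexample $W$. Set $\Gamma=\Gamma_W$. The ring $k^\Gamma$ is projective in $\mathcal D_W$. So it is $F_W(A)$ for some $A\in\langle W\rangle$, and its structure maps lift to $A$.

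Thus $A$ is separable modulo the ideal $\mathfrak I$ of morphisms in $\mathfrak I_W$ which factor through $\langle W\rangle$. The indecomposables vanishing modulo $\mathfrak I$ are strictly below $W$. So by Proposition 4.1.2, $A\cong k^\Sigma$ modulo $\mathfrak I$.

Since $k^\Gamma$ is indecomposable as a ring, it is $F_W(k^{G/Q})$ for one orbit $G/Q$. The module $k^{G/Q}$ is indecomposable, because $G$ is a $2$-group. It is therefore a summand of $A$, and lies in the cell of $W$.

By Theorem 1.2.2(3), $\operatorname{End}(k^\Gamma)\cong k\Gamma$ is a quotient of the local ring $\operatorname{End}(k^{G/Q})$. So $\Gamma$ is a $2$-group, and $W$ is good. ∎

### 4.2. The group of odd dimensional modules

**Theorem 4.2.1.** *The tensor product of two odd dimensional indecomposable $kG$-modules has exactly one odd dimensional indecomposable summand. The resulting group $\mathbb T(G)$ has no non-trivial elements of odd order.*

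*Proof.* Choose $\mathcal A$ to contain the modules in question, and take $W=k$. By Benson and Carlson [BC], an indecomposable $M$ has $k\in\langle M\rangle$ if and only if its dimension is odd. The category $\mathcal D_k=\mathcal A/\mathfrak I_k$ is semisimple, and these modules are its simple objects.

A semisimple category cannot have type I or II, so $k$ is étale. By Theorem 4.1.4, $\Gamma_k$ is a $2$-group. Its representations are semisimple, so it is trivial.

Hence $\mathcal D_k$ is the category of representations of a connected diagonalisable group scheme. Its simple objects are invertible, and its character group has no odd torsion. ∎

### 4.3. Divisibility by four

A morphism $f$ is *negligible* if $fg$ has trace zero for all $g$. The negligible morphisms form the ideal $\mathfrak I_k$. Relative traces from proper subgroups are negligible, and so is any morphism whose restriction to a subgroup is negligible.

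For an endomorphism $f$ of a $kC$-module $V$, let $\tau(f)$ be its trace on $J(V)$. For an endomorphism of $V\otimes V'$, write $\operatorname{tr}_1$ and $\operatorname{tr}_2$ for the partial traces over the first and second factors.

**Lemma 4.3.1.** *For $f\in\operatorname{End}_{kC}(V\otimes V')$ we have*
$$\tau(f)+\tau(\operatorname{tr}_1f)+\tau(\operatorname{tr}_2f)=\tau\bigl(\operatorname{tr}_2((1\otimes y)f)\bigr)=\tau\bigl(\operatorname{tr}_1((y\otimes1)f)\bigr).$$

*Proof.* By symmetry it suffices to prove the first equality. Only diagonal blocks contribute, so we may take $V$ and $V'$ indecomposable. If either is trivial, both sides vanish.

If both are $kC$, write $f(1\otimes g)=\sum f^g_{a,b}\,a\otimes b$, with $a,b,g\in C$. Then
$$\begin{aligned}\tau(f)&=\textstyle\sum_g(f^g_{1,g}+f^g_{\sigma,\sigma g}),\\ \tau(\operatorname{tr}_1f)&=\textstyle\sum_g(f^g_{1,g}+f^g_{1,\sigma g}),\\ \tau\bigl(\operatorname{tr}_2((1\otimes\sigma)f)\bigr)&=\textstyle\sum_g(f^g_{1,\sigma g}+f^g_{\sigma,\sigma g}).\end{aligned}$$
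These add up to zero, as required. ∎

We now apply the preceding sections to the $2$-group $G\times C$.

**Lemma 4.3.2.** *Let $W$ be an indecomposable $k(G\times C)$-module with $\dim J(W)$ odd. Suppose that the action of $y$ on some module in $\mathcal A$ is not in $\mathfrak I_W$. Then $W$ is induced from an odd dimensional module for a complement to $C$.*

*Proof.* Since $\dim J(W)$ is odd, an endomorphism of $W$ is nilpotent if and only if it is killed by $\tau$.

Let $r\colon V''\to V'$ be a radical morphism, and let $f\colon W\otimes V'\to W\otimes V''$ be arbitrary. By Lemma 4.3.1,
$$\tau\bigl(\operatorname{tr}_2((1\otimes yr)f)\bigr)=\tau\bigl(r\circ\operatorname{tr}_1((y\otimes1)f)\bigr)=0,$$
since the endomorphism in the middle is nilpotent. By rigidity, every endomorphism of $W$ in the tensor ideal generated by $yr$ is of the form appearing on the left. So $yr\in\mathfrak I_W$.

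Now $\sigma$ gives a tensor automorphism of the identity functor of $\mathcal D_W$, and we have shown that $y$ kills the radical of every projective. The monoidal endofunctor $\mathsf H$ kills $y\neq0$, and so kills all projectives. It follows that the projective cover $P$ of $\mathbf 1$ has $\operatorname{Ker}y=\operatorname{Im}y\cong\mathbf 1$. Thus $P$ is an extension of $\mathbf 1$ by itself.

The objects with trivial composition factors therefore form a finite tensor category of Frobenius–Perron dimension two. By Etingof and Gelaki [EG], it has a tensor functor to the category of modules for $k[x]/(x^2)$, with $x$ primitive and triangular structure $1+x\otimes x$. This functor either lands in vector spaces or is an equivalence. The target has no non-trivial tensor automorphism of its identity, so the first alternative holds. In particular $\operatorname{Fr}P\neq0$.

So $\mathcal D_W=\operatorname{Rep}\mathcal G$, with $\sigma$ a central involution in $\mathcal G$. The trivial module $P/yP$ is projective for $\mathcal G/\langle\sigma\rangle$. This group is therefore linearly reductive, and contains no $\alpha_2$ by Nagata's theorem [DG, IV §3]. Hence $W$ is étale.

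By Theorem 4.1.4, the cell of $W$ contains some $k^{(G\times C)/Q}$. Since $y$ is non-zero on its image, $\sigma\notin Q$. The module $W$ is relatively $Q$-projective, so it is induced from $Q$ by Green's indecomposability theorem. In particular it is free over $C$, and $\dim W=2\dim J(W)\equiv2\pmod4$. So $Q$ has index two, and the inducing module has odd dimension. ∎

**Theorem 4.3.3.** *If $M$ is an odd dimensional indecomposable $kG$-module, then every indecomposable summand of $M\otimes M^*$ other than $k$ has dimension divisible by four.*

*Proof.* By Theorem 4.2.1, these summands have even dimension. Suppose that one has dimension $n\equiv2\pmod4$, and let $p$ be a projection onto it. Both partial traces of $p$ have trace zero, and so are nilpotent.

Set $V=\square M$, and consider the endomorphism $f=\square p$ of $V\otimes V^*$. Its partial traces are also nilpotent, while $\tau(f)=\binom n2=1$. By Lemma 4.3.1,
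$$\tau\bigl(\operatorname{tr}_2((1\otimes y)f)\bigr)=1.$$
So $V$ has an indecomposable summand $W$, with $\dim J(W)$ odd, on which the component of this endomorphism is invertible. Then $\mathrm{id}_W$ is in the tensor ideal generated by $y$. By Lemma 4.3.2, $W$ is induced from an odd dimensional module for a complement $Q$ to $C$.

Thus $\sigma$ exchanges two odd dimensional summands of $V{\downarrow_Q}$, and $y$ is not negligible there. If $Q=G$, this contradicts Theorem 4.2.1. Otherwise $Q_0=Q\cap G$ has index two in $G$, and $Q=\langle Q_0,g\sigma\rangle$ with $g\in G\setminus Q_0$.

Let $E=\operatorname{End}_{kQ_0}(M)$, and let $\bar E$ be its semisimple quotient by the negligible maps. Write $a'=gag^{-1}$. For every $a\in E$, the $kG$-endomorphism $a+a'$ has trace zero, and so is nilpotent.

This forces $a\mapsto a'$ to be the identity on $\bar E$. Otherwise it would exchange two simple factors, or act on a matrix factor by conjugation by a non-trivial involution. In the first case take $a$ to be the identity of one factor. In the second, take a Jordan block with a basis exchanged by the involution, and let $a$ project onto one basis vector. Either way $a+a'$ is a non-zero idempotent of $\bar E$.

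For $a\in E$, the map $\rho(a)=a\otimes a'$ is a $kQ$-endomorphism of $V$, and $\sigma\rho(a)\sigma=\rho(a')$. Now work modulo negligible $kQ$-maps. Then $\rho$ is additive, since the cross terms are relative traces from $Q_0$, and it factors through $\bar E$. So $\sigma$ commutes with every $\rho(a)$.

Write $1=\sum a_i$ with the $a_i$ primitive orthogonal idempotents of $E$. The restriction of $\rho(a_i)V$ to $Q_0$ is a tensor product of two indecomposable modules. By Theorem 4.2.1, $\rho(a_i)V$ is therefore zero or simple modulo negligible maps. So $\sigma$ acts on it as a scalar, necessarily $1$. Hence $y$ is negligible on $V{\downarrow_Q}$, a contradiction. ∎

### 4.4. Other fields

Fix $G$, the dimensions of the modules, and the odd order to be excluded. Each assertion of Theorems 4.2.1 and 4.3.3 is then a first order statement about matrices over $k$. The theory of algebraically closed fields of characteristic two is complete. So these assertions hold over every such field, and the theorem in the Preface is proved.

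## Chapter 5. Examples and problems

**Example 5.1.** The hypothesis on $\mathcal G/\mathcal G^0$ in Theorem 3.4.3 is needed. The stable categories of $A_5$ and $A_4$ are equivalent. So the three linear characters of $A_4$ give a separable ring for $A_5$ which does not come from an $A_5$-set. This is why Proposition 4.1.2 and Theorem 4.1.4 have to be proved together.

**Example 5.2.** Divisibility by four is not a formal consequence of part (1) of the theorem. Extend the extraspecial group of order $27$ and exponent three by an involution which fixes the centre and inverts the central quotient. A faithful three dimensional module $M$ has $M\otimes M^*$ equal to the sum of $k$ and four simple modules of dimension two.

In odd characteristic, the analogue of part (1) fails even for $p$-groups; see [VZ].

**Question 5.3.** The torsion subgroup of $\mathbb T(G)$ is a $2$-group. Is its exponent bounded in terms of $G$?

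**Question 5.4.** Which other indecomposable modules $W$ have a category $\mathcal D_W$ that can be described explicitly?
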